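# The epidemic threshold for frogs with death on every transitive graph of superlinear growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every transitive graph of superlinear growth, we show that the critical density of the frog model with death is asymptotic to the reciprocal of the expected range of one frog, as the lifetime tends to infinity. This proves, in sharp form, the phase-transition conjecture of Angel, de la Riva, Hermon and Shi. The main step is a threshold theorem for symmetric Poissonian epidemics that uses no geometry beyond a Green function bound. It also gives $p_c\sim 1/\text{degree}$ for spread-out percolation on all transitive graphs of superlinear growth, and for all regular graphs with vanishing return probability.

## 1. Introduction

All graphs are infinite, simple, connected and locally finite. Place an independent Poisson($\lambda$) number of sleeping frogs at each vertex of a transitive graph $G$, and wake those at a vertex $o$. A woken frog makes a random number $J_t$ of simple random walk steps, wakes all frogs at the vertices it visits, and dies. All walks and lifetimes are independent.

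We assume that $\mathbb EJ_t=t$ and that $(J_t/t)_{t\ge1}$ is uniformly integrable. Poisson $J_t$ gives continuous-time frogs with lifespan $t$, and geometric $J_t$ gives removal at rate $1/t$. Let $\lambda_c(t)$ be the critical density for infinitely many vertices to be visited with positive probability. Let $m(t)$ be the expected number of distinct vertices visited by one frog.

Our starting point is the idea used by Grimmett and Li [GL] for Brownian particles in $\mathbb R^d$, which goes back to Kuulasmaa [Ku]. Give each particle in advance the set it would infect. The infected set is then an out-cluster of a random directed graph, and time plays no further role. A first-moment bound on generations gives extinction when $\lambda m(t)<1$. We prove that this bound is asymptotically exact.

### Previous results

Alves, Machado and Popov [AMP] proved that there is a phase transition on $\mathbb Z^d$, $d\ge2$, and on regular trees. For lifespan $t$, Angel, de la Riva, Hermon and Shi [ARHS] conjectured that $0<\lambda_c(t)<\infty$ and $0<t_c(\lambda)<\infty$ on every transitive graph of superlinear growth, where $t_c$ is the critical lifespan. They proved everything except $t_c(\lambda)<\infty$, which they obtained for nonamenable graphs and for polynomial growth. They left open intermediate growth and amenable exponential growth. Mönch and Klippel [MK] found the asymptotics of $\lambda_c(t)$ as $t\to0$. They also reduced a second conjecture of [ARHS], that both critical curves are continuous and strictly decreasing, to the same finiteness statement.

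For Bernoulli bond percolation, $p_c<1$ on these graphs was proved in [DGRSY], and on all uniformly transient graphs in [EST]. Hartarsky, Severo and Teixeira [HST] recently proved $p_c\le C/\text{degree}$ for transitive graphs of superlinear growth. That constant cannot in general be taken near $1$, even for large degree [EH]. The sharp constant $1$ was known for high-dimensional lattices [Ke], for uniformly nonamenable graphs of large girth and degree [BNP], and for spread-out percolation on $\mathbb Z^d$ [Pe] and on transitive graphs of superlinear polynomial growth [ST].

### New results

**Theorem A.** *On every transitive graph of superlinear growth,*
$$\lim_{t\to\infty}\lambda_c(t)\,m(t)=1 .$$
*If the graph is transient, then $\lambda_c(t)\sim g/t$, where $g$ is the expected number of visits of simple random walk to its starting point.*

In particular $\lambda_c(t)\to0$, so $t_c(\lambda)<\infty$ for all $\lambda>0$. This proves the first conjecture of [ARHS]. With [MK, Theorem A] it also proves the second.

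The transient case follows from a general theorem. Let $V$ be a countable set and $b\ge1$ an integer. A *contact* $\gamma$ consists of a source $s(\gamma)\in V$ and a range $R(\gamma)\subset V$ with $|R(\gamma)|\le b$. Put
$$\mathrm{Out}(A)=\{\gamma:s(\gamma)\in A\},\qquad \mathrm{In}(Z)=\{\gamma:R(\gamma)\cap Z\ne\varnothing\}.$$
Let $\mu$ be a measure on contacts, and set $P(x,y)=\mu(\mathrm{Out}(x)\cap\mathrm{In}(y))$. Consider the following hypotheses.

- **(H1)** $P$ is symmetric and stochastic.
- **(H2)** $\mu(\mathrm{Out}(x))\le\Lambda/b$ for all $x$.
- **(H3)** $\sum_{n\ge1}P^n(x,y)\le\varepsilon/b$ for all $x,y$.

Let $\omega$ be a Poisson process of contacts with intensity $\beta\mu$, so that $\beta$ is the reproduction number. Let $I(A)$ be the smallest set $I\supset A$ such that $R(\gamma)\subset I$ whenever $\gamma\in\omega$ and $s(\gamma)\in I$.

**Theorem B.** *For all $\beta>1$, $\Lambda<\infty$ and $\delta>0$ there exist $\ell\in\mathbb N$ and $\varepsilon>0$ with the following property. Whenever (H1)–(H3) hold, every set $A$ of $\ell b$ sites satisfies $\mathbb P(|I(A)|=\infty)\ge1-\delta$.*

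**Corollary C.**

1. *For every $\delta>0$ there is $\varepsilon>0$ such that the following holds. If simple random walk on a $d$-regular graph returns to its starting point with probability at most $\varepsilon$, from every starting point, then $1/(d-1)\le p_c\le(1+\delta)/d$.*
2. *Let $G$ be transitive of superlinear growth, and let $G_r$ join distinct vertices at distance at most $r$. Then $p_c(G_r)\deg(G_r)\to1$ as $r\to\infty$.*

### Method

Suppose the infected set $I$ is finite. We maintain a set $A$ known to lie in $I$ and a set $Z$ known to avoid it. These define an electrical network. We find a long directed chain of contacts that crosses the voltage drop, and ask whether its midpoint lies in $I$. Either answer increases the effective conductance by a fixed amount.

Chains therefore become exponentially more likely to exist at each round, while each round costs only a factor $4$ in a union bound. So the procedure is unlikely ever to stop. But it must stop if $I$ is finite.

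Measuring the value of an answer by electrical energy is inspired by mistake bounds for the perceptron on a graph [HP]. The concentration argument is Janson's [J].

Points of $\omega$ are treated as distinguishable even when they are equal as contacts. We use the Mecke formula [LaP, Ch. 4]: for $F\ge0$,
$$\mathbb E\sum_{\text{distinct points }\gamma_1,\dots,\gamma_n\text{ of }\omega}F(\gamma_1,\dots,\gamma_n;\ \omega\setminus\{\gamma_1,\dots,\gamma_n\})=\sum_{\gamma_1,\dots,\gamma_n}\mathbb EF(\gamma_1,\dots,\gamma_n;\omega)\prod_i\beta\mu(\gamma_i).$$

## 2. The network

Fix $\beta,\Lambda,\delta$ and ignore contacts of zero mass. The integer $\ell=\ell(\beta,\delta)$ is specified in §5. We then take an integer $L$ sufficiently large, put
$$\kappa=L^{-1/2}\le 1/100,\qquad \eta=L^{-4},$$
and finally take $\varepsilon$ sufficiently small. Constants $C_L$ depend only on $\beta,\Lambda,\ell,L$. Inner products use counting measure.

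A *forward step* from $x$ is a pair $(\gamma,y)$ with $s(\gamma)=x$ and $y\in R(\gamma)$, each such pair having probability $\mu(\gamma)$. A *backward step* from $x$ is a contact $\gamma\in\mathrm{In}(x)$, chosen with probability $\mu(\gamma)$. By (H1) both are probability distributions, and the new site, $y$ or $s(\gamma)$, has law $P(x,\cdot)$. Put
$$q(x,y)=\mu(\mathrm{In}(x)\cap\mathrm{In}(y)).$$
Then $q(x,x)=1$ and $\sum_yq(x,y)\le b$.

A *state* is a pair $(A,Z)$ of finite subsets of $V$. Define
$$a_0=P1_A,\qquad z_0(x)=\mu(\mathrm{Out}(x)\cap\mathrm{In}(Z)),\qquad N=(|A|+b|Z|)/\eta,$$
$$a=\min(\kappa,a_0/\eta),\qquad z=\min(\kappa,bz_0/\eta),\qquad w=1+a+z .$$
Note that $\sum a\le|A|/\eta$ and $\sum(a+z)\le N$.

Consider the walk which, at $x$, makes an *$A$-stop* with probability $a(x)/w(x)$, makes a *$Z$-stop* with probability $z(x)/w(x)$, and otherwise makes a forward step. Let
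$$K=\sum_{n\ge0}(w^{-1}P)^nw^{-1}.$$
This is the Green function of the rate-one $P$-walk killed at rate $a+z$. It is symmetric and entrywise at most $\Gamma=\sum_{n\ge0}P^n$. Set
$$f=Ka,\qquad h=1-f,\qquad U=\langle a,h\rangle .$$
Thus $f$ is the probability of an $A$-stop, $Kz$ is the probability of a $Z$-stop, and $U$ is an effective conductance. The first step gives
$$wf=a+Pf,\qquad wh=z+Ph. \tag{1}$$

A state is *admissible of level $k$* if $|A|+b|Z|=k\ell b$ and $U\ge N/100$. Its set of bad sites is
$$\mathcal B=A\cup Z\cup\{y:P(a+z)(y)>\kappa/100\}\cup\{y:\mu(\mathrm{In}(y)\cap\mathrm{In}(Z))>1/200\}.$$
Since $\sum_y\mu(\mathrm{In}(y)\cap\mathrm{In}(Z))\le b|Z|\le N$, we have
$$|\mathcal B|\le301N/\kappa. \tag{2}$$

A *positive set* is a set of $\ell b$ sites in $V_+=\{h\ge1/4\}\setminus\mathcal B$. A *negative set* is a set of $\ell$ sites in $V_-=\{f\ge1/4\}\setminus\mathcal B$ such that $q(x,y)\le1/(200\ell)$ for any two distinct members.

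**Lemma 1.** *Let $(A,Z)$ be admissible of level $k$. If $S$ is positive, then $(A\cup S,Z)$ is admissible of level $k+1$. If $T$ is negative, then so is $(A,Z\cup T)$.*

*Proof.* In both cases $N$ increases by $\nu=\ell b/\eta$. Primes refer to the new state. In the first case put $\phi=h$, $\chi=a$ and $u=\bar u=P1_S/\eta$. In the second put $\phi=f$, $\chi=z$ and
$$\bar u=bP1_T/\eta,\qquad u(x)=\frac b\eta\,\mu\big(\mathrm{Out}(x)\cap\mathrm{In}(T)\setminus\mathrm{In}(Z)\big).$$
For negative $T$, inclusion–exclusion gives
$$\mu(\mathrm{In}(T)\setminus\mathrm{In}(Z))\ge\ell-\frac{\ell}{200}-\binom\ell2\frac1{200\ell}\ge0.99\ell .$$
So in both cases $0\le u\le\bar u$, $\sum\bar u=\nu$ and $\sum(\bar u-u)\le0.01\nu$. By (H3),
$$\bar u\le\Gamma\bar u\le\ell\varepsilon/\eta\le\kappa .$$
The function $\chi$ increases by $v=\min(\kappa-\chi,u)\ge(1-\chi/\kappa)u$.

The resolvent identity $K=K'+KvK'$ gives $\phi-\phi'=K(v\phi')$. Hence $\phi'\ge\phi-0.01$. By symmetry of $K$, the increment $U'-U$ equals $\langle v,h'\rangle-\langle f,vh'\rangle$ in the first case and $\langle f,vf'\rangle$ in the second. Thus in both cases
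$$U'-U=\langle v,\phi\phi'\rangle\ge\langle v,\phi^2\rangle-0.01\nu\ge\langle\bar u,\phi^2-\chi/\kappa\rangle-0.02\nu .$$

At each added site $y$, (1) gives $P\phi(y)\ge1/4-\kappa\ge1/5$, so $P(\phi^2)(y)\ge0.04$. Also $P\chi(y)/\kappa\le0.01$, since $y\notin\mathcal B$. By symmetry of $P$ the last inner product is at least $0.03\nu$. Therefore $U'-U\ge\nu/100$. ∎

The empty state is admissible of level $0$ and has $V_+=V$. So $(A,\varnothing)$ is admissible of level $1$ whenever $|A|=\ell b$.

## 3. Good chains have large total weight

Fix an admissible state of level $k\ge1$. A *chain* is a sequence of contacts $\pi=(\gamma_0,\dots,\gamma_n)$, $n\ge1$, whose sources $x_i=s(\gamma_i)$ satisfy $x_{i+1}\in R(\gamma_i)$. It is *clean* if:

- **(C1)** apart from at most one pair $(i,j)$ of the form $(i,i+2)$, we have $x_j\in R(\gamma_i)$ only when $j\in\{i,i+1\}$;
- **(C2)** $q(x_i,x_j)\le1/(200\ell)$ whenever $|i-j|\ge2$.

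**Lemma 2.** *Let $0\le r\le n\le2L$. Fix $\gamma_r$ and, if $r<n$, fix $x_{r+1}\in R(\gamma_r)$. Complete the chain by forward steps from $x_{r+1}$ and then backward steps from $x_r$. The result is clean with probability at least $1-C_L\varepsilon$.*

*Proof.* By (H3), each new site takes any given value with conditional probability at most $\varepsilon/b$. So it lies in any given previously generated range with probability at most $\varepsilon$. For the same reason, $\mathbb Eq(x_i,x_j)\le\varepsilon$ for $i\ne j$, unless $\{i,j\}=\{r,r+1\}$.

A new forward range contains a given previously generated site with probability at most $b\sup P\le\varepsilon$. A new backward range $R(\gamma_{i-1})$ contains $x_j$, for $j>i$, with probability $\mathbb Eq(x_i,x_j)$.

The only relation left uncontrolled is $x_{r+1}\in R(\gamma_{r-1})$, which (C1) allows. Markov's inequality and a union bound finish the proof. ∎

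The start of a chain is *anchored* if $x_0\in A$. Its end is *anchored* if $\gamma_n\in\mathrm{In}(Z)$. A start or end that is not anchored is *free*. Define
$$\alpha=\begin{cases}a(x_1)/a_0(x_1)&\text{anchored start},\\1&\text{free start},\end{cases}\qquad\alpha'=\begin{cases}z(x_n)/z_0(x_n)&\text{anchored end},\\|R(\gamma_n)|&\text{free end},\end{cases}$$
$$\rho(\pi)=\alpha\alpha'\prod_{i=1}^nw(x_i)^{-1},\qquad\mu(\pi)=\prod_{i=0}^n\mu(\gamma_i).$$
Note that $\alpha\le1/\eta$ and $\alpha'\le b/\eta$.

A chain is *good* if it is clean and satisfies the following conditions.

- **(G1)** $L^{1/4}\le n\le2L$, and $n=2L$ unless both start and end are anchored.
- **(G2)** None of $\gamma_1,\dots,\gamma_{n-1}$ lies in $\mathrm{Out}(A)\cup\mathrm{In}(Z)$.
- **(G3)** If the start is free, $\{x_1,\dots,x_L\}$ contains a negative set $T(\pi)$.
- **(G4)** If the end is free, $R(\gamma_{L+1})\cup\dots\cup R(\gamma_{2L-1})$ contains a positive set $S(\pi)$.

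We fix deterministic choices of $T(\pi)$ and $S(\pi)$.

**Lemma 3.** $\sum_{\pi\text{ good}}\rho(\pi)\mu(\pi)\ge N/400$.

*Proof.* We cut good chains out of walks that carry the electrical current.

**Step 1: a measure on walks.** Choose $(\gamma_0,x_1)$, with $s(\gamma_0)\in A$ and $x_1\in R(\gamma_0)$, with mass $\mu(\gamma_0)a(x_1)/a_0(x_1)$. Then $x_1$ has mass function $a$. Run the walk of §2 from $x_1$, writing $(\gamma_i,x_{i+1})$ for its forward steps. Let $\zeta\le\infty$ be the index of its last site. If it makes a $Z$-stop, append a contact $\gamma_\zeta$ drawn from $\mu$ conditioned on $\mathrm{Out}(x_\zeta)\cap\mathrm{In}(Z)$.

Call the resulting measure $\Theta$. Its total mass is at most $N$. Counting with multiplicity, symmetry of $K$ gives
$$\text{mass of visits to }x=w(x)f(x)\le2,\qquad\text{mass of forward steps }(\gamma,y)=f(s(\gamma))\mu(\gamma)\le\mu(\gamma). \tag{3}$$

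Let $H_i=h(x_i)$ for $1\le i\le\zeta$. For $i>\zeta$, let $H_i$ be $0$ after an $A$-stop and $1$ after a $Z$-stop. This is the martingale of conditional probabilities of never making an $A$-stop, an event of mass $U$. Put
$$\sigma=\inf\{i:H_i\ge1/2\},\qquad\tau=\min\big(\sigma+L,\ \inf\{i:H_i>3/4\}\big).$$

By Lévy's zero–one law, $\Theta(\sigma<\infty)\ge U$. Given the past at time $\sigma$, the maximal inequality shows that $1-H$ later exceeds $3/4$ with probability at most $2/3$. Call a walk *crossing* if $\sigma<\infty$ and $H_i\ge1/4$ for all $i\ge\sigma$. Crossing walks have mass at least $U/3\ge N/300$. They make no $A$-stop, and their sites satisfy
$$f(x_i)\ge1/4\quad(1\le i<\tau),\qquad h(x_i)\ge1/4\quad(i\ge\tau). \tag{4}$$

**Step 2: windows.** We assign to each crossing walk a chain, its *window*. If $\zeta\le2L$, the window is $(\gamma_0,\dots,\gamma_\zeta)$, and we put $j=0$. Otherwise it is $(\gamma_j,\dots,\gamma_{j+2L})$, where $j$ is the integer in $[0,\zeta-2L]$ nearest to $\tau-L-1$.

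Discard all walks that have a forward step using a contact in $\mathrm{Out}(A)\cup\mathrm{In}(Z)$. By (3), their mass is at most $|A|+b|Z|=\eta N$.

For the remaining walks, the window satisfies (G2). Its start is anchored exactly when $j=0$, and its end is anchored exactly when its last contact is $\gamma_\zeta$. Multiplying transition probabilities, and using (3) for a free start, we obtain
$$\Theta(\text{remaining walks with window }\pi)\le\rho(\pi)\mu(\pi). \tag{5}$$

Put $\tau'=\max(\tau,L+1)$, which is a stopping time. The definition of $j$ gives
$$\text{free start}\ \Rightarrow\ j+L<\tau,\qquad\qquad\text{free end}\ \Rightarrow\ j+L+1=\tau'. \tag{6}$$

**Step 3: unclean windows have mass at most $C_L\varepsilon N$.** There are three cases.

*(a) $j=0$, or both start and end are free and $j+1=\sigma$.* Condition on the walk up to its arrival at $x_1$ or $x_\sigma$, respectively. Apply Lemma 2 to the subsequent forward steps, ignoring stops. It remains to control the range of a final contact $\gamma_\zeta$. At a site $x$, the probability of a $Z$-stop whose contact contains a given site $y$ is at most $(b/\eta)P(x,y)\le\varepsilon/\eta$. A union bound gives the claim in this case.

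*(b) The start is free and the end is anchored.* By (5), the measure of such windows is dominated by choosing the last contact with mass $\alpha'\mu$ and then making backward steps. The total mass of this choice is $\sum z\le N$. Apply Lemma 2.

*(c) Both start and end are free and $j+1\ne\sigma$.* Then $j+1=\tau-L<\sigma$, so $h(x_{j+1})<1/2$ and $h(x_\tau)>3/4$. Hence the window contains consecutive sites $(x,y)$ that are *steep*, meaning that $f(x)\ge1/4$ and $h(y)-h(x)>1/(4L)$. Orthogonality of martingale increments and (3) give
$$\sum_{x,y}f(x)P(x,y)(h(y)-h(x))^2\le N .$$
Therefore $\sum_{(x,y)\text{ steep}}P(x,y)\le64L^2N$. For each position of the steep pair, (5) dominates the measure of such windows by choosing that step and extending it forwards and backwards. Apply Lemma 2 and sum over the positions.

Discard the walks with unclean windows.

**Step 4: three further discards.** First discard walks that make a $Z$-stop with $\zeta<L^{1/4}$. Their mass is at most $\kappa L^{1/4}N$.

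Next discard walks with more than $L/4$ visits to $\mathcal B$. By (2) and (3), their mass is at most $2408N/(\kappa L)$.

Finally, for a forward step with index $\tau'\le i\le\tau'+L-2$, let
$$F_i=(R(\gamma_i)\cap V_+)\setminus\bigcup_{\tau'\le i'<i}R(\gamma_{i'}).$$
Call the step *thin* if $x_{i+1}\in F_i$ and $|F_i|\le4\ell b/L$. Given the past, this has probability at most $\mu(\mathrm{Out}(x_i))\cdot4\ell b/L\le4\Lambda\ell/L$, by (H2). Discard walks with more than $L/4$ thin steps. Their mass is at most $16\Lambda\ell N/L$.

The total mass discarded in Steps 2–4 is at most
$$\big(L^{-4}+C_L\varepsilon+L^{-1/4}+2408L^{-1/2}+16\Lambda\ell/L\big)N\le N/1200 .$$
So mass at least $N/400$ remains.

**Step 5: the remaining windows are good.** Cleanliness, (G1) and (G2) hold by construction.

Suppose the start is free. By (4) and (6), at least $3L/4$ of $x_{j+1},\dots,x_{j+L}$ lie in $V_-$. Choose $\ell$ of them with pairwise nonconsecutive indices. By (C2) they are distinct and form a negative set.

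Suppose the end is free. Consider the $L-1$ steps with indices from $\tau'=j+L+1$ to $j+2L-1$. By (4), each has $x_{i+1}\in F_i$, except for at most $L/4$ that land in $\mathcal B$ and at most one allowed by (C1). At most $L/4$ are thin. So at least $L/2-2\ge L/4$ of the disjoint sets $F_i$ have more than $4\ell b/L$ elements. Their union contains a positive set.

The lemma now follows from (5). ∎

## 4. Good chains are present in $\omega$

For each admissible state $\mathsf s$ of positive level, fix a finite family $\mathcal G_{\mathsf s}$ of good chains with
$$M_{\mathsf s}:=\sum_{\pi\in\mathcal G_{\mathsf s}}\rho(\pi)\mu(\pi)\ge N/500 .$$
For $\pi=(\gamma_0,\dots,\gamma_n)$, put $W_{\mathsf s}(\pi)=\beta^{-(n+1)}\rho(\pi)1\{\pi\in\mathcal G_{\mathsf s}\}$. Let $X_{\mathsf s}(\omega)$ be the sum of $W_{\mathsf s}$ over all sequences of distinct points of $\omega$. By the Mecke formula, $\mathbb EX_{\mathsf s}=M_{\mathsf s}$.

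**Lemma 4.** *There is $c(\beta)>0$, depending only on $\beta$, such that for every admissible state $\mathsf s$ of level $k\ge1$,*
$$\mathbb P(X_{\mathsf s}<M_{\mathsf s}/2)\le e^{-c(\beta)\ell k}.$$

*Proof.* We drop the subscript $\mathsf s$. Fix $\pi=(\gamma_0,\dots,\gamma_n)\in\mathcal G$ and add its contacts to $\omega$ as extra *planted* points. Let $Y_\pi=X(\omega+\pi)-X(\omega)$ and $C_\beta=2\beta/(\beta-1)$. We claim that
$$\mathbb EY_\pi\le D:=11C_\beta b/\eta. \tag{7}$$

A chain counted by $Y_\pi$ consists of maximal *runs* of planted points, *bridges* of points of $\omega$ between runs, and a possibly empty *prefix* and *suffix* of points of $\omega$. By the Mecke formula, each point of $\omega$ is summed against $\beta\mu$, which cancels its factor $\beta^{-1}$. Each planted point keeps its factor $\beta^{-1}$. We assign $\alpha$ to the prefix and $\alpha'$ to the suffix, and drop factors $w^{-1}$ where convenient. The pieces have the following total weights.

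- **Prefixes leading to a given source $x$.** Nonempty anchored prefixes, summed over all lengths, contribute at most $Ka(x)\le1$. Free prefixes of any one length, including zero, contribute at most $1$. An empty anchored prefix contributes at most $1/\eta$.
- **Suffixes leaving a given range $R$.** Nonempty anchored suffixes, summed over all lengths, contribute at most $\sum_{y\in R}Kz(y)\le b$. Free suffixes of any one length contribute at most $b$. An empty anchored suffix contributes at most $b/\eta$.
- **Bridges from $R$ to $x$.** These contribute at most $\sum_{y\in R}\sum_{r\ge1}P^r(y,x)\le\varepsilon$.
- **Runs.** By (C1), a run from $\gamma_i$ to $\gamma_j$ has $i\le j$. There are at most two such runs, and each has at least $j-i$ points. So the runs with a given first point, or with a given last point, contribute at most $C_\beta$.

Chains with two or more runs contain a bridge, so together they contribute at most $C_L\varepsilon b\le b/\eta$.

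For chains with one run, call the start *pinned* if it is anchored and the prefix is empty. Define a pinned end in the same way. By (G2), a pinned start or end uses $\gamma_0$ or $\gamma_n$.

- If neither is pinned, the contribution is at most $C_\beta(2L+2)^3b\le C_\beta b/\eta$.
- If only the start is pinned, then by (G1) the run determines the length of a free suffix. The contribution is at most $2C_\beta\cdot\eta^{-1}\cdot2b$. The same bound holds if only the end is pinned.
- If both are pinned, the run goes from $\gamma_0$ to $\gamma_n$. By (G1), the contribution is at most $2b\eta^{-2}\beta^{-L^{1/4}}\le b/\eta$.

Summing these bounds proves (7).

Let $\psi(\theta)=\mathbb Ee^{-\theta X}$. Both $X$ and $Y_\pi$ are increasing in $\omega$. The Mecke formula, Harris's inequality and Jensen's inequality give
$$-\psi'(\theta)=\sum_{\pi\in\mathcal G}\rho(\pi)\mu(\pi)\,\mathbb E\big[e^{-\theta X}e^{-\theta Y_\pi}\big]\ge M\psi(\theta)e^{-\theta D}.$$
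Hence $\log\psi(1/D)\le-(1-e^{-1})M/D$, and
$$\mathbb P(X<M/2)\le e^{M/(2D)}\psi(1/D)\le e^{-M/(8D)}.$$
Since $M\ge k\ell b/(500\eta)$, we may take $c(\beta)=1/(44000C_\beta)$. ∎

## 5. Proof of Theorem B

Choose $\ell$ so that $\sum_{k\ge1}4^{k-1}e^{-c(\beta)\ell k}\le\delta$. Let $|A_1|=\ell b$ and $I=I(A_1)$. Call a state $(A,Z)$ *truthful* if $A\subset I$ and $Z\cap I=\varnothing$.

A good chain $\pi$ for an admissible state $(A,Z)$ has at most two *successors*. They are $(A\cup S(\pi),Z)$ if its end is free, and $(A,Z\cup T(\pi))$ if its start is free. By Lemma 1, each is admissible of the next level.

Suppose the state is truthful and $\pi$ consists of points of $\omega$. We check that some successor is truthful. If $x_i\in I$, then $R(\gamma_j)\subset I$ for all $j\ge i$. So an anchored start puts every $x_i$ in $I$, while an anchored end puts none of them in $I$. In particular the start and end are not both anchored, and $n=2L$. If $x_{L+1}\in I$, the end is free and $S(\pi)\subset I$. Otherwise the start is free and $T(\pi)\cap I=\varnothing$.

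Now run the following procedure, starting from $\mathsf s_1=(A_1,\varnothing)$ and $\omega_1=\omega$. At round $k$:

1. Stop if $X_{\mathsf s_k}(\omega_k)<M_{\mathsf s_k}/2$.
2. Otherwise choose a chain $\pi_k$ of distinct points of $\omega_k$, with probability proportional to $W_{\mathsf s_k}$.
3. Let $\mathsf s_{k+1}$ be a truthful successor, and let $\omega_{k+1}=\omega_k\setminus\pi_k$.

A truthful admissible state of level $k$ satisfies
$$\frac{k\ell b}{100\eta}\le U\le\frac{|A|}\eta\le\frac{|I|}\eta .$$
So the procedure stops if $I$ is finite.

Given $\omega$ and the past, a particular chain $\pi$ is chosen at round $i$ with probability at most $2W_{\mathsf s_i}(\pi)/M_{\mathsf s_i}$. The probability of stopping at round $k$ is therefore at most
$$\mathbb E\sum\ \prod_{i<k}\frac{2W_{\mathsf s_i}(\pi_i)}{M_{\mathsf s_i}}\ 1\Big\{X_{\mathsf s_k}\Big(\omega\setminus\bigcup_{i<k}\pi_i\Big)<\frac{M_{\mathsf s_k}}2\Big\}.$$
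Here the sum is over disjoint chains $\pi_1,\dots,\pi_{k-1}$ in $\omega$ and over *all* choices of successors, truthful or not.

Apply the Mecke formula. The configuration inside the indicator becomes a Poisson process of intensity $\beta\mu$, so Lemma 4 bounds the expected indicator by $e^{-c(\beta)\ell k}$. Summing backwards from $i=k-1$, each $\pi_i$ contributes a factor $2$, and each choice of successor contributes at most $2$. Thus
$$\mathbb P(|I|<\infty)\le\sum_{k\ge1}4^{k-1}e^{-c(\beta)\ell k}\le\delta .\qquad∎$$

## 6. Proof of Theorem A

As in [GL], sample every frog's trajectory in advance. Draw an arrow from $x$ to each vertex visited by a frog from $x$. The set of visited vertices is the out-cluster of $o$. Its $n$th generation has mean size at most $(\lambda m(t))^n$, so $\lambda_c(t)m(t)\ge1$.

For the upper bound it suffices, by transitivity, to show that some finite set has an infinite out-cluster with positive probability.

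### 6.1 Truncation

Let $(X_k)$ be simple random walk, with transition probabilities $p_k$, and put $e_n=\mathbb E|\{X_0,\dots,X_n\}|$. If $G$ is transient, decomposing by last visits gives $e_n\sim n/g$. Hence $m(t)\sim t/g$.

If $G$ is recurrent and has superlinear growth, it is roughly isometric to $\mathbb Z^2$ [W, §5]. Its balls then have volume of order $r^2$, and it satisfies the Gaussian bounds [B, Ch. 6]
$$p_k(x,y)\le\frac Ck e^{-d(x,y)^2/(Ck)},\qquad (p_k+p_{k+1})(x,y)\ge\frac ck\quad\text{if }d(x,y)\le\sqrt k. \tag{8}$$
Decomposing by first visits gives $n+1\le e_n\sum_{k\le n}p_k(o,o)\le2n+1$. So in this case $e_n\asymp n/\log n$.

Fix a small $\theta>0$. Put $n_0=\lceil\theta t\rceil$ and $n_1=\lceil t/\theta\rceil$, and let a frog wake only the sites of
$$R=\{X_k:n_0\le k\le\min(J_t,n_1)\}.$$
Let $\bar b=\mathbb E|R|$. Then
$$0\le m(t)-\bar b\le e_{n_0}+\mathbb E[e_{J_t};J_t>n_1].$$

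Write $\xi_t=1$ in the transient case and $\xi_t=\log t$ in the recurrent case. For large $t$, the right side is at most $C(\theta t+\mathbb E[J_t;J_t>t/\theta])/\xi_t$, with $C$ independent of $\theta$. Uniform integrability gives $\mathbb P(J_t\ge t/2)\ge c$, so $m(t)\ge ct/\xi_t$. Hence $\bar b/m(t)\to1$ as $t\to\infty$ and then $\theta\to0$. For fixed small $\theta$ we also have $\bar b\asymp t/\xi_t$.

It remains to show, for fixed $\beta>1$ and small $\theta$, that the truncated model with $\lambda=\beta/\bar b$ survives for all large $t$. Constants may now depend on $\beta$ and $\theta$.

Put $P(x,y)=\mathbb P_x(y\in R)/\bar b$. Decomposing by the last visit to $y$ gives
$$\mathbb P_x(y\in R)=\sum_{k=n_0}^{n_1}c_k\,p_k(x,y),$$
where by transitivity $c_k\ge0$ does not depend on $x$ or $y$. So $P$ is symmetric and stochastic, and
$$P^j\text{ is a convex combination of the }p_k\text{ with }jn_0\le k\le jn_1. \tag{9}$$

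### 6.2 Transient graphs

Take $b=n_1$, and let $\mu$ give the contact $(x,S)$ mass $\mathbb P_x(R=S)/\bar b$. Then (H1) holds, and (H2) holds with $\Lambda$ independent of $t$.

The sequence $u_k=\sup_{x,y}p_k(x,y)$ is nonincreasing and satisfies $u_{2k}=p_{2k}(o,o)$. It is therefore summable. By (9),
$$b\sum_{j\ge1}P^j(x,y)\le n_1\sum_{j\ge1}u_{jn_0}\le\frac{2n_1}{n_0}\sum_{k\ge n_0/2}u_k\longrightarrow0 .$$
So (H3) holds for large $t$, and Theorem B gives survival.

### 6.3 Recurrent graphs

Here we use a dynamic block argument as in [GL], with a branching approximation inside blocks as in [Pe]. By (8), (9) and the strong Markov property,
$$\bar b\sup_{x,y}P(x,y)\to0,\qquad\mathbb E|R|^2\le2e_{n_1}^2\le C\bar b^2. \tag{10}$$

Let $\varphi:\mathbb Z^2\to G$ be a rough isometry and let $r=\lceil\sqrt t\rceil$. For $v\in\mathbb Z^2$, let $D_v$ be the ball of radius $r$ about $\varphi(C_1rv)$, where the integer $C_1$ makes these balls disjoint.

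If $X_{k+1}$ lies in a ball of radius $r-1$, then $X_k$ lies in the concentric ball of radius $r$. So (8) and (9) give $P^j(x,D_{v'})\ge c/j$ for all large $j$, whenever $x\in D_v$ and $v'$ is adjacent to $v$. Fix such a $j$ with $\beta^jc/j\ge4$.

**The branching process.** Let an individual at $x$ produce a Poisson($\lambda$) number of independent copies of $R$ under $\mathbb P_x$, with one child at each site of each copy. The number of children has mean $\beta$ and variance $\lambda\mathbb E|R|^2\le C\bar b$.

Start from $n_*=\lceil C_2\bar b\rceil$ distinct sites of $D_v$, which is possible for large $t$. The number of generation-$j$ individuals in $D_{v'}$ has mean at least $4n_*$ and variance at most $Cn_*\bar b$, with $C$ independent of $C_2$. Choose $C_2$ so that, with probability at least $0.96$, all four neighbouring balls receive at least $2n_*$ such individuals. The total population $Y$ up to generation $j$ then satisfies $\mathbb EY\le C'\bar b$.

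**The exploration.** We maintain a set of *reserved* sites, and examine frogs only at reserved sites. A block is *seeded* when it is assigned $n_*$ reserved, unexamined sites in its ball. Initially we seed block $0$. Fix a large constant $H$.

Process the seeded blocks one at a time, each only once. To process $v$, run the branching process from its seeds for $j$ generations, one parent at a time. *Keep* a child, and reserve its site, if all of the following hold:

- its parent is a seed or was kept;
- its site is not yet reserved;
- its site is within distance $Hr$ of $D_v$;
- fewer than $H\bar b$ sites have been reserved while processing $v$.

Seeds and kept individuals reproduce using the actual frogs at their sites, which have not been examined before. Other individuals use independent auxiliary randomness. Given the past, the whole process thus has the branching law above. All reserved sites belong to the out-cluster of the initial seeds.

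Block $v$ *succeeds* if at least $n_*$ generation-$j$ individuals are kept in each neighbouring ball. In that case we use their sites to seed the neighbours that have not been seeded before.

**The success probability.** The budget $H\bar b$ matters only if $Y\ge H\bar b$. For large $H$ this has probability at most $0.01$.

By (8) and (9), for large $H$ the distance restriction removes at most $n_*/100$ generation-$j$ individuals in expectation, uniformly in large $t$. Fix such an $H$.

Only boundedly many blocks can reserve sites within distance $Hr$ of $D_v$. So that region always contains at most $C_H\bar b$ reserved sites. Collisions with reserved sites, or between siblings, therefore remove in expectation at most
$$\beta^j\,\mathbb EY\,(\beta C_H\bar b+\beta^2)\sup P=o(\bar b)$$
generation-$j$ individuals, by (10).

By Markov's inequality, for large $t$ each processed block succeeds with conditional probability at least $0.9$. The successful blocks therefore dominate the cluster of the origin in site percolation on $\mathbb Z^2$ with parameter $0.9$ [GM, Lemma 1]. The critical value for that model is at most $7/8$ [GS]. So with positive probability infinitely many sites are reserved. This proves Theorem A. ∎

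## 7. Proof of Corollary C

**Part 1.** The lower bound is the usual branching bound. For the upper bound take $b=\Lambda=1$ and $\beta=1+\delta$, and give mass $1/d$ to each contact $(x,\{y\})$ with $y$ adjacent to $x$.

Directed edges are then open independently with probability $p=1-e^{-\beta/d}\le\beta/d$. The out-cluster of a vertex has the law of its cluster in bond percolation with parameter $p$, because an exploration tests each edge in at most one direction.

Let $\varepsilon'=\sup_x\sum_{n\ge1}P^n(x,x)$, which is at most $\varepsilon/(1-\varepsilon)$. We have $P(x,y)\le1/d=P^2(x,x)$, and
$$P^{i+j}(x,y)\le\tfrac12\big(P^{2i}(x,x)+P^{2j}(y,y)\big).$$
Taking $j=i$ and $j=i+1$ gives $\sum_{n\ge1}P^n(x,y)\le3\varepsilon'$. So Theorem B applies when $\varepsilon$ is small.

**Part 2.** The case of polynomial growth is [ST]. Otherwise balls in $G$ have volume at least $cr^3$, and hence $|\partial S|\ge c|S|^{2/3}$ for the edge boundary of every finite set $S$ [LP, Chs. 6–7]. Let $\Delta$ and $d_r$ be the degrees of $G$ and $G_r$, and let $P_r$ be the simple random walk kernel of $G_r$.

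Take an edge $xy$ of $G$ with $x\in S$ and $y\notin S$, and a vertex $u$ in the ball $B(x,r-1)$. One of $xu$ and $uy$ is an edge of $G_r$ leaving $S$. Each such edge arises in at most $2\Delta$ ways, and $d_r\le\Delta|B(x,r-1)|$. Hence, uniformly in $r$,
$$\sum_{x\in S,\,y\notin S}P_r(x,y)\ge\frac{|\partial S|}{2\Delta^2}\ge c'|S|^{2/3}.$$

By [MP], this inequality implies that the lazy kernel $Q_r=(\mathrm{Id}+P_r)/2$ satisfies $Q_r^n(x,x)\le Cn^{-3/2}$, with $C$ independent of $r$. Also $Q_r^n(x,x)\le2^{-n}+1/d_r$. By dominated convergence,
$$\sum_{n\ge0}P_r^n(x,x)=\frac12\sum_{n\ge0}Q_r^n(x,x)\longrightarrow1 .$$
So the return probability on $G_r$ tends to $0$, and Part 1 applies. ∎

## References

- [AMP] O. Alves, F. Machado, S. Popov, Phase transition for the frog model, *Electron. J. Probab.* 7 (2002).
- [ARHS] O. Angel, D. de la Riva, J. Hermon, Y. Shi, Existence and sharpness of the phase transition for the frog model on transitive graphs, arXiv:2512.06640.
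- [B] M. Barlow, *Random Walks and Heat Kernels on Graphs*, Cambridge, 2017.
- [BNP] I. Benjamini, A. Nachmias, Y. Peres, Is the critical percolation probability local?, *Probab. Theory Related Fields* 149 (2011).
- [DGRSY] H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo, A. Yadin, Existence of phase transition for percolation using the Gaussian free field, *Duke Math. J.* 169 (2020).
- [EH] P. Easo, T. Hutchcroft, The critical percolation probability is local, preprint (2023).
- [EST] P. Easo, F. Severo, V. Tassion, Counting minimal cutsets and $p_c<1$, *Forum Math. Pi* (2025).
- [GL] G. Grimmett, Z. Li, Brownian snails with removal: epidemics in diffusing populations, arXiv:2009.02495.
- [GM] G. Grimmett, J. Marstrand, The supercritical phase of percolation is well behaved, *Proc. Roy. Soc. London A* 430 (1990).
- [GS] G. Grimmett, A. Stacey, Critical probabilities for site and bond percolation models, *Ann. Probab.* 26 (1998).
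- [HP] M. Herbster, M. Pontil, Prediction on a graph with a perceptron, *NIPS* 19 (2006).
- [HST] I. Hartarsky, F. Severo, A. Teixeira, Weighted isoperimetry implies percolation, arXiv:2609.07768.
- [J] S. Janson, Poisson approximation for large deviations, *Random Structures Algorithms* 1 (1990).
- [Ke] H. Kesten, Asymptotics in high dimensions for percolation, in *Disorder in Physical Systems*, Oxford, 1990.
- [Ku] K. Kuulasmaa, The spatial general epidemic and locally dependent random graphs, *J. Appl. Probab.* 19 (1982).
- [LaP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge, 2017.
- [LP] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge, 2016.
- [MK] C. Mönch, A. Klippel, Critical-curve regularity for finite-lifespan frog models via local-to-global comparisons, arXiv:2609.29699.
- [MP] B. Morris, Y. Peres, Evolving sets, mixing and heat kernel bounds, *Probab. Theory Related Fields* 133 (2005).
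- [Pe] M. Penrose, On the spread-out limit for bond and continuum percolation, *Ann. Appl. Probab.* 3 (1993).
- [ST] P. Spanos, M. Tointon, Spread-out percolation on transitive graphs of polynomial growth, arXiv:2404.17262.
- [W] W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge, 2000.
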